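\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{prb}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A gap in the type and cotype of non-reflexive spaces]{A gap in the type and cotype of non-reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Banach space of type $2$ that has cotype $q$ for every $q>2$ is superreflexive, as is a space of cotype $2$ that has type $p$ for every $p<2$. This settles the limiting case left by the examples of James and of Pisier and Xu. Both statements remain true for weak type $2$ and weak cotype $2$. Quantitatively, if a non-superreflexive space has type $p$ and cotype $q$ for all $p<2<q$, then its type $2$ and cotype $2$ constants on $n$ vectors are each at least $(\log n)^{1/2-o(1)}$. We show that the exponent $1/2$ is optimal.
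\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How close to Hilbert space the type and cotype of a non-reflexive space can be has been studied since the 1970s. For a Banach space $X$, let $T_n(X)$ and $C_n(X)$ be the least constants such that, for all $x_1,\ldots,x_n\in X$,
\begin{equation*}
C_n(X)^{-2}\sum_{i=1}^n\|x_i\|^2\leqslant\E\Big\|\sum_{i=1}^n\e_ix_i\Big\|^2\leqslant T_n(X)^2\sum_{i=1}^n\|x_i\|^2,
\end{equation*}
where the $\e_i$ are independent random signs. The space has type $2$ when $(T_n(X))_n$ is bounded and cotype $2$ when $(C_n(X))_n$ is bounded. By a theorem of S. Kwapie\'n \cite{K}, a space with both properties is isomorphic to a Hilbert space.

R. C. James \cite{J1} found the first non-reflexive space of non-trivial type. W. J. Davis and J. Lindenstrauss \cite{DL} reached every type $p<2$, and James \cite{J2} then reached type $2$. G. Pisier and Q. Xu \cite{PX} (see also \cite[Chapter 12]{P3}) controlled type and cotype simultaneously by real interpolation. For each $q>2$ they obtained a non-reflexive space of type $2$ and cotype $q$, and for each $p<2$ one of type $p$ and cotype $2$. Their scale also contains a single space that has type $p$ and cotype $q$ for all $p<2<q$.

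One case lies between these examples and Kwapie\'n's theorem. Can a non-reflexive space have type $2$ and, at the same time, cotype $q$ for \emph{every} $q>2$? We have not found this question, or its dual, answered in the literature. The answer is negative.

\begin{thmA}\label{A}
Let $X$ be a Banach space that satisfies one of the following.
\begin{itemize}
\item[(i)] $X$ has type $2$, and it has cotype $q$ for every $q>2$.
\item[(ii)] $X$ has cotype $2$, and it has type $p$ for every $p<2$.
\end{itemize}
Then $X$ is superreflexive.
\end{thmA}

The closest earlier criteria impose a strong restriction on both sides. The first is that $X$ is superreflexive whenever $T_n(X)C_n(X)=o(\log n)$. This comes from the logarithmic growth of the triangular projection \cite{KP}, together with the finite dimensional form of Kwapie\'n's theorem \cite{T}. In Theorem \ref{A}, by contrast, one of the two sequences may grow at any rate $n^{o(1)}$. The second is the theorem of W. B. Johnson that a space of weak type $2$ and weak cotype $2$ is reflexive (see \cite[Chapter 14]{P2}). Weak cotype $2$ implies cotype $q$ for all $q>2$, so the next result contains Johnson's theorem.

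\begin{thmA}\label{B}
Theorem \ref{A} remains true if type $2$ is replaced by weak type $2$ in (i), and cotype $2$ is replaced by weak cotype $2$ in (ii).
\end{thmA}

The argument is quantitative, and it applies to every choice of signs rather than only to their average. It shows that, for spaces close to Hilbert space, the logarithm in the first criterion has to be shared between the two factors.

\begin{thmA}\label{C}
Let $X$ be a non-superreflexive Banach space and let $r>2$.
\begin{itemize}
\item[(i)] If $X$ has cotype $q$ for every $q>2$, then there is $c>0$ such that for every $n\geqslant8$ the unit ball of $X$ contains vectors $x_1,\ldots,x_n$ with
\[
\min_{\pm}\Big\|\sum_{i=1}^n\pm x_i\Big\|\geqslant c\sqrt n\,(\log n)^{1/r}.
\]
In particular, $T_n(X)\geqslant c(\log n)^{1/r}$.
\item[(ii)] If $X$ has type $p$ for every $p<2$, then there is $c>0$ such that $C_n(X)\geqslant c(\log n)^{1/r}$ for every $n\geqslant8$.
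\end{itemize}
\end{thmA}

The gap in Theorem \ref{A} (i) can also be bounded from below in terms of the type $2$ constant alone.

\begin{thmA}\label{D}
For every $T\geqslant1$ there is $\delta>0$ such that every Banach space that has type $2$ with constant at most $T$, and has cotype $2+\delta$ with some constant, is superreflexive.
\end{thmA}

Finally, the exponents in Theorem \ref{C} cannot be raised beyond $1/2$. The example below is a complex interpolation counterpart of the middle space in the Pisier--Xu scale. What we need from it is a separate bound for each of the two constants.

\begin{thmA}\label{E}
There are a non-reflexive Banach space $Z$ and a constant $C$ such that $T_n(Z)\leqslant C\sqrt{\log n}$ and $C_n(Z)\leqslant C\sqrt{\log n}$ for all $n\geqslant2$.
\end{thmA}

The proofs of Theorems \ref{A}--\ref{D} take place in a space with an equal signs additive basis. These bases were introduced by A. Brunel and L. Sucheston \cite{BS1,BS2}, and they occur as spreading models of every non-reflexive space \cite{AMS}. The norm of a vector in such a space is a function of the path traced by its partial sums, and it does not depend on the speed at which this path is traced. A Gaussian sum of $2^L$ basis vectors is a random walk, and L\'evy's construction of Brownian motion splits it into $L$ independent zigzags. Cotype close to $2$ forces these zigzags to be of comparable size, once the walk has been repeated a suitable number of times. A second use of cotype adds up their contributions, and the total is too large for type $2$.

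Repeating a block many times in such a basis is a device used by M. I. Ostrovskii and B. Randrianantoanina \cite{OR} to embed graphs. These bases were also recently used by J. van Neerven \cite{vN} to deduce superreflexivity from the vector-valued Stein inequality, and in \cite[Proposition 2.8]{Z} to study non-superreflexive spaces whose type and cotype indices equal $2$. Our passage from averages to all choices of signs follows V. Milman's proof of Dvoretzky's theorem (see \cite{MS}).

The paper is organized as follows. Section \ref{prelim} collects the known results that we use. Section \ref{walks} contains the main estimate, from which Theorems \ref{A}--\ref{D} are deduced in Section \ref{consequences}. Section \ref{example} proves Theorem \ref{E} and can be read independently of Sections \ref{walks} and \ref{consequences}.

\section{Preliminaries}\label{prelim}

Banach spaces are real, and complex ones are regarded as real. Cotype $q$ means that $(\sum\|x_i\|^q)^{1/q}\leqslant C(\E\|\sum\e_ix_i\|^2)^{1/2}$ for some $C$ and all finite sequences. Type $p$ is defined by the reverse inequality with exponent $p$. The letters $g_i$ and $g_{m,i}$ denote independent standard Gaussian variables. We use the following facts, which can be found in \cite{MS,P2,P3}.
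\begin{itemize}
\item[(a)] If $X$ has cotype $q$ with constant $C$, then $C_n(X)\leqslant Cn^{1/2-1/q}$, by H\"older's inequality. A space of non-trivial type has some finite cotype \cite{MaP}.
\item[(b)] If $X$ has type $p$, then $X^*$ has cotype $p/(p-1)$. Also, $C_n(X)\leqslant T_n(X^*)$.
\item[(c)] If $X$ has non-trivial type, then $X$ and $X^*$ are K-convex \cite{P1}. That is, the projections onto the spans of the $\e_i$ and of the $g_i$ are bounded on $L_2(X)$ and on $L_2(X^*)$. In this case there is $K$ with $T_n(X^*)\leqslant KC_n(X)$ for all $n$.
\item[(d)] $X$ is superreflexive if and only if $X^*$ is. Superreflexivity fails if, for every $n$, there are $x_1,\ldots,x_n\in B_X$ and $\psi_1,\ldots,\psi_n\in B_{X^*}$ such that $\psi_i(x_j)$ equals $1$ for $i\leqslant j$ and $0$ for $i>j$.
\end{itemize}

For an operator $u:\ell_2^n\to X$, put $\ell(u)=(\E\|\sum g_iue_i\|^2)^{1/2}$ and $a_k(u)=\inf\{\|u-v\|:\operatorname{rank}v<k\}$. The space $X$ has \emph{weak cotype} $2$ if there is $w$ such that $a_k(u)\leqslant wk^{-1/2}\ell(u)$ for all $n$, $k$ and $u$. This is a local property, so it passes to $X^{**}$. The space $X$ has \emph{weak type} $2$ if and only if it is K-convex and $X^*$ has weak cotype $2$. See \cite{MiP} and \cite[Chapters 10 and 11]{P2}.

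\subsection*{Equal signs additive norms}
We write the elements of $c_{00}$ as finite lists of scalars.

\begin{prp}\label{esa}
Let $X$ be non-superreflexive. There is a norm $\|\cdot\|$ on $c_{00}$, with $\|e_1\|=1$, such that $(c_{00},\|\cdot\|)$ is finitely representable in $X$ and the following hold.
\begin{itemize}
\item[(i)] Inserting or deleting zeros does not change the norm of a list.
\item[(ii)] Replacing two adjacent entries by their sum does not increase the norm.
\item[(iii)] If these two entries have the same sign, the norm is unchanged.
\end{itemize}
\end{prp}

This is due to Brunel and Sucheston \cite{BS1}, \cite[Lemma 1]{BS2}; see \cite[Lemma 2.2 and Theorem 2.3]{OR}. It also follows by applying \cite[Sections 3 and 10]{AMS} to a non-reflexive space that is finitely representable in $X$.

Given such a norm, define
\[
|(a_1,\ldots,a_N)|=\|(a_1,-a_1,a_2,-a_2,\ldots,a_N,-a_N)\|
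\]
and
\[
\gamma(N)=\big(\E|(g_1,\ldots,g_N)|^2\big)^{1/2}.
\]
By (i) and (ii), setting some of the $a_m$ equal to zero does not increase $|a|$. This is the unconditionality of the skipped differences of the basis; compare \cite{BS2,FOSZ}. By convexity,
\begin{equation}\label{unc}
|(\theta_ma_m)_m|\leqslant2|(a_m)_m|\quad\text{whenever all }\theta_m\in[-1,1].
\end{equation}

\begin{lem}\label{lip}
For all $a\in\R^N$ we have $|a|\leqslant8\sqrt{\gamma(N)}\,\|a\|_2$.
\end{lem}

\begin{proof}
By Jensen's inequality and \eqref{unc}, $\sqrt{2/\pi}\,|(1,\ldots,1)|\leqslant2\gamma(N)$. Hence $|(1,\ldots,1)|\leqslant3\gamma(N)$. Let $\|a\|_2=1$ and $\tau>0$. The entries with $|a_m|>\tau$ have $\ell_1$-norm at most $1/\tau$, so they contribute at most $2/\tau$ to $|a|$. By \eqref{unc}, the other entries contribute at most $6\tau\gamma(N)$. Take $\tau=\gamma(N)^{-1/2}$.
\end{proof}

\section{Random walks in equal signs additive spaces}\label{walks}

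In this section we prove the estimate on which Theorems \ref{A}--\ref{D} rest. For $t\in\R^n$, we write $t_k^*$ for the $k$-th largest of the numbers $|t_1|,\ldots,|t_n|$.

\begin{thm}\label{main}
Let $L\geqslant2$ be an integer and let $X$ be a non-superreflexive space of cotype $2+2/L$. Put
\[
k=2^{L+1}\qquad\text{and}\qquad\Lambda=\frac{\sqrt L}{8\,C_L(X)}.
\]
For every $n\geqslant k$ there are $x_1,\ldots,x_n$ in the unit ball of $X$ such that, for all $t\in\R^n$,
\begin{equation}\label{mainineq}
\Big\|\sum_{i=1}^nt_ix_i\Big\|\geqslant\max\bigg\{\frac{\|t\|_\infty}{2},\ \Lambda\Big(\sum_{i=1}^n\min\{|t_i|,t_k^*\}^2\Big)^{1/2}\bigg\}.
\end{equation}
\end{thm}

The proof is given at the end of the section, after four lemmas. Fix $L$ and $X$ as in the statement, and a norm as in Proposition \ref{esa}. By finite representability, this norm has cotype $2+2/L$, and it satisfies the cotype $2$ inequality on $L$ vectors with constant $C_L(X)$.

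For $t\in\R^n$ and $N\geqslant1$, let $S_N(t)$ be the random list obtained by writing, one after another, the $N$ blocks
\begin{equation}\label{block}
\Big(t_1g_{m,1},\ \ldots,\ t_ng_{m,n},\ -\sum_{i=1}^nt_ig_{m,i}\Big),\qquad m=1,\ldots,N.
\end{equation}
Each block describes a random walk followed by a return to zero. The map $t\mapsto S_N(t)$ is linear, and Proposition \ref{esa} (i) gives
\begin{equation}\label{column}
\|S_N(e_i)\|=|(g_{1,i},\ldots,g_{N,i})|.
\end{equation}
Put $\rho_N(t)=(\E\|S_N(t)\|^2)^{1/2}$. Since Gaussian variables are symmetric, $\rho_N$ is a $1$-unconditional norm on $\R^n$. In particular, it is increasing in each $|t_i|$, and
\begin{equation}\label{rholower}
\rho_N(e_i)=\gamma(N),\qquad\rho_N(t)\geqslant\gamma(N)\|t\|_\infty.
\end{equation}

\begin{lem}\label{levy}
Let $\mathbf 1=(1,\ldots,1)\in\R^{2^L}$. For every $N$,
\[
\rho_N(\mathbf 1)^2\geqslant\frac{2^L}{4\,C_L(X)^2}\sum_{j=0}^{L-1}2^{-j}\gamma(2^jN)^2.
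\]
\end{lem}

\begin{proof}
Consider the orthonormal Haar basis of $\R^{2^L}$. It consists of a constant vector and, for each $0\leqslant j<L$, of $2^j$ vectors of level $j$. These are supported on the dyadic intervals of length $l_j=2^{L-j}$. Each equals $l_j^{-1/2}$ on the left half of its interval and $-l_j^{-1/2}$ on the right half.

Expand each of the $N$ vectors $(g_{m,i})_i$ in this basis. The coefficients are independent standard Gaussian variables. As the block \eqref{block} depends linearly on $(g_{m,i})_i$, we obtain
\[
S_N(\mathbf 1)=Y+Y_0+\cdots+Y_{L-1},
\]
where $Y$ comes from the constant vector and $Y_j$ from the vectors of level $j$. The summands are independent and symmetric. Jensen's inequality allows us to drop $Y$, and by symmetry we may insert independent signs. Thus
\[
\rho_N(\mathbf 1)^2\geqslant\E\Big\|\sum_{j=0}^{L-1}\e_jY_j\Big\|^2\geqslant C_L(X)^{-2}\sum_{j=0}^{L-1}\E\|Y_j\|^2.
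\]

The Haar vectors of level $j$ have sum zero, so the last entry of each block of $Y_j$ vanishes. Delete these entries and merge the entries in each half of each dyadic interval of length $l_j$. By Proposition \ref{esa} (i) and (iii), the norm is unchanged. The result is the list
\[
\tfrac12\,l_j^{1/2}\,(\xi_1,-\xi_1,\ldots,\xi_{2^jN},-\xi_{2^jN}),
\]
where the $\xi_s$ are independent standard Gaussian variables. Therefore $\E\|Y_j\|^2=\frac14\,2^{L-j}\gamma(2^jN)^2$.
\end{proof}

\begin{lem}\label{flat}
If $t\in\R^n$ satisfies $\|t\|_2^2\geqslant2^{L+1}\|t\|_\infty^2$, then
\[
\rho_N(t)^2\geqslant\frac{\|t\|_2^2}{8\,C_L(X)^2}\sum_{j=0}^{L-1}2^{-j}\gamma(2^jN)^2.
\]
\end{lem}

\begin{proof}
Assume $t\neq0$ and put $v=2^{-L-1}\|t\|_2^2$, so that $t_i^2\leqslant v$ for all $i$. Starting from the left, cut off $2^L-1$ consecutive intervals of indices, each as short as possible subject to $\sum t_i^2\geqslant v$. Each of these sums is less than $2v$. Hence the procedure can be carried out, and the sum over the remaining indices is at least $2v$. We obtain a partition of $\{1,\ldots,n\}$ into $2^L$ intervals, with sums $v_1,\ldots,v_{2^L}\geqslant v$.

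In every block of $S_N(t)$, merge the entries in each of these intervals. This does not increase the norm, and the new list has the distribution of $S_N(\sqrt{v_1},\ldots,\sqrt{v_{2^L}})$. By monotonicity, $\rho_N(t)\geqslant\sqrt v\,\rho_N(\mathbf 1)$. Now apply Lemma \ref{levy}.
\end{proof}

The next lemma is the only place where we use that the cotype is close to $2$.

\begin{lem}\label{scale}
We have $\gamma(N)\to\infty$. Moreover, there are arbitrarily large $N$ such that
\begin{equation}\label{good}
2^{-j}\gamma(2^jN)^2\geqslant\tfrac12\gamma(N)^2\qquad\text{for all }0\leqslant j<L.
\end{equation}
\end{lem}

\begin{proof}
Let $q=2+2/L$. Apply the cotype inequality to the vectors $g_m(e_{2m-1}-e_{2m})$, and then Jensen's inequality. This gives $\gamma(N)\geqslant cN^{1/q}$, with $c>0$ independent of $N$. Put $\omega_s=2^{-s}\gamma(2^s)^2$. Since $1-2/q=1/(L+1)$,
\begin{equation}\label{omega}
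\omega_s\geqslant c^2\,2^{-s/(L+1)}.
\end{equation}

Suppose that \eqref{good} fails for $N=2^s$ whenever $s\geqslant s_0$. Then we can choose $s_0<s_1<\cdots$ with $s_{m+1}-s_m<L$ and $\omega_{s_{m+1}}<\omega_{s_m}/2$. It follows that
\[
\omega_{s_m}\leqslant2^{-m}\omega_{s_0}\leqslant2^{-(s_m-s_0)/L}\omega_{s_0}.
\]
This contradicts \eqref{omega} for large $m$.
\end{proof}

\begin{lem}\label{realize}
Fix $n$. For all sufficiently large $N$ there are $x_1,\ldots,x_n\in X$ such that, for all $t\in\R^n$,
\[
\frac{\rho_N(t)}{2\gamma(N)}\leqslant\Big\|\sum_{i=1}^nt_ix_i\Big\|\leqslant\frac{\rho_N(t)}{\gamma(N)}.
\]
\end{lem}

\begin{proof}
Fix $t$ with $\rho_N(t)=1$, and regard $W=\|S_N(t)\|$ as a function of $(g_{m,i})\in\ell_2^{Nn}$. By \eqref{column}, Lemma \ref{lip} and the Cauchy--Schwarz inequality, its Lipschitz constant is at most $8\sqrt{\gamma(N)}\,\|t\|_2$. By \eqref{rholower}, $\|t\|_2\leqslant\sqrt n/\gamma(N)$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}W\leqslant64n/\gamma(N)$. As $\E W^2=1$, we have $(1-\E W)^2\leqslant\operatorname{Var}W$, and hence
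\[
\E(W-1)^2\leqslant128n/\gamma(N).
\]

The unit sphere of $\rho_N$ has a $\frac1{10}$-net with at most $21^n$ points. Since $\gamma(N)\to\infty$, Chebyshev's inequality shows that for large $N$ there is a realization with $\frac9{10}\leqslant\|S_N(t)\|\leqslant\frac{11}{10}$ at every point of the net. For this realization, the usual approximation by the net gives
\[
\tfrac79\,\rho_N(t)\leqslant\|S_N(t)\|\leqslant\tfrac{11}9\,\rho_N(t)\qquad\text{for all }t\in\R^n.
\]
Embed the span of $S_N(e_1),\ldots,S_N(e_n)$ into $X$ with distortion less than $14/11$, and rescale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $N$ that satisfies \eqref{good} and is large enough for Lemma \ref{realize}. Let $x_1,\ldots,x_n$ be the vectors given by that lemma. By \eqref{rholower}, $\|x_i\|\leqslant1$ and $\|\sum t_ix_i\|\geqslant\|t\|_\infty/2$.

Given $t$, put $\tilde t_i=\min\{|t_i|,t_k^*\}$. At least $k$ coordinates of $\tilde t$ equal $\|\tilde t\|_\infty$, so Lemma \ref{flat} applies to $\tilde t$. Together with monotonicity and \eqref{good}, it yields
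\[
\rho_N(t)^2\geqslant\rho_N(\tilde t)^2\geqslant\frac{L\,\gamma(N)^2}{16\,C_L(X)^2}\,\|\tilde t\|_2^2.
\]
Therefore $\|\sum t_ix_i\|\geqslant\Lambda\|\tilde t\|_2$.
\end{proof}

\section{Type, cotype and superreflexivity}\label{consequences}

We now deduce the first four theorems of the introduction. For Theorems \ref{A}, \ref{C} and \ref{D} it is enough to take all $t_i=\pm1$ in \eqref{mainineq}, which gives
\begin{equation}\label{signs}
\min_\pm\Big\|\sum_{i=1}^n\pm x_i\Big\|\geqslant\frac{\sqrt{nL}}{8\,C_L(X)},\qquad T_n(X)\,C_L(X)\geqslant\frac{\sqrt L}8\qquad(n\geqslant2^{L+1}).
\end{equation}

\begin{proof}[Proof of Theorems \ref{A} and \ref{C}]
Let $X$ be non-superreflexive and of cotype $q$ for all $q>2$. For $n\geqslant8$, apply \eqref{signs} with $L=\lfloor\log_2n\rfloor-1$. By (a), $C_L(X)\leqslant CL^{1/2-1/r}$, and Theorem \ref{C} (i) follows.

Suppose instead that $X$ is non-superreflexive and has type $p$ for all $p<2$. By (b) and (d), Theorem \ref{C} (i) applies to $X^*$. By (c), $C_n(X)\geqslant T_n(X^*)/K$, which proves Theorem \ref{C} (ii).

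In the first case $T_n(X)$ is unbounded, and in the second case $C_n(X)$ is unbounded. This is Theorem \ref{A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $c_L$ be the supremum of $C_L(X)$ over all spaces $X$ with type $2$ constant at most $T$. It is finite, since $C_L(X)\leqslant\sqrt L$ always. For each $L$, choose such a space $X_L$ with $C_L(X_L)\geqslant c_L/2$. The $\ell_2$-sum of the $X_L$ has type $2$, so $c_L=o(\sqrt L)$ by (a). Fix $L\geqslant2$ with $8Tc_L<\sqrt L$ and put $\delta=2/L$. A non-superreflexive space satisfying the hypotheses would contradict \eqref{signs}.
\end{proof}

For weak type we need the full strength of \eqref{mainineq}.

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $X$ is non-superreflexive, has weak type $2$, and has cotype $q$ for all $q>2$. Let $w$ be the weak cotype $2$ constant of $X^*$, and let $K$ be the norm of the Gaussian projection on $L_2(X^*)$. By (a), we may fix $L$ so that $\Lambda>8wK$.

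For a large even $n$, take the vectors $x_i$ of Theorem \ref{main}. They are linearly independent. Let $F$ be their span and let $(f_i)_i$ be the dual basis of $F^*$. If $\|\sum t_ix_i\|\leqslant1$, then by \eqref{mainineq} the $k$ largest coordinates of $t$ are bounded by $2$, and the others have $\ell_2$-norm at most $1/\Lambda$. Hence
\[
\Big\|\sum_{i=1}^ny_if_i\Big\|_{F^*}\leqslant2k\|y\|_\infty+\|y\|_2/\Lambda\qquad(y\in\R^n).
\]
Since $\E\max_{i\leqslant n}g_i^2=O(\log n)$, for $n$ large enough we get
\[
\Big(\E\Big\|\sum_{i=1}^ng_if_i\Big\|_{F^*}^2\Big)^{1/2}\leqslant2\sqrt n/\Lambda.
\]

By the Bartle--Graves theorem, the restriction map $X^*\to F^*$ has a continuous right inverse $\Phi$ with $\|\Phi(f)\|\leqslant2\|f\|$. Put $x_i^*=\E\big[g_i\Phi(\sum_jg_jf_j)\big]$, and define $u:\ell_2^n\to X^*$ by $ue_i=x_i^*$. Then $x_i^*$ extends $f_i$, and $\ell(u)\leqslant4K\sqrt n/\Lambda$. Testing on the $x_i$ shows that $\|uy\|\geqslant\|y\|_\infty$ for all $y$.

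Let $v:\ell_2^n\to X^*$ have rank less than $n/2$. The orthogonal projection $P$ onto $\ker v$ has trace greater than $n/2$, so $\|Pe_i\|_2^2>1/2$ for some $i$. The unit vector $y=Pe_i/\|Pe_i\|_2$ satisfies $vy=0$ and $y_i>1/\sqrt2$. Consequently,
\[
\frac1{\sqrt2}\leqslant a_{n/2}(u)\leqslant w\sqrt{\frac2n}\;\ell(u)\leqslant\frac{4\sqrt2\,wK}{\Lambda},
\]
contrary to the choice of $L$. This proves the first assertion.

Now let $X$ have weak cotype $2$ and type $p$ for all $p<2$. Then $X^*$ is K-convex and $X^{**}$ has weak cotype $2$, so $X^*$ has weak type $2$. It also has cotype $q$ for all $q>2$. By the first assertion $X^*$ is superreflexive, and hence so is $X$.
\end{proof}

The proofs give superreflexivity without identifying the moduli of convexity and smoothness. We do not know the answer to the following.

\begin{prb}
Let $X$ have type $2$ and cotype $q$ for every $q>2$. Does $X$ admit, for every $p<2$, an equivalent norm with modulus of smoothness of power type $p$?
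\end{prb}

\section{A non-reflexive space with optimal growth}\label{example}

In this section we prove Theorem \ref{E}. As in \cite{PX}, we interpolate between bounded variation and the supremum norm. We use the complex method, for which we refer to \cite[Chapter 4]{BL}. All constants implied by $\lesssim$ are absolute.

On $\C^N$ modulo the constant vectors, with indices taken modulo $N$, consider the norms
\[
\|f\|_{(0)}=\sum_k|f_{k+1}-f_k|,\qquad\|f\|_{(1)}=\min_{c\in\C}\max_k|f_k-c|.
\]
Let $Z_N$ be the complex interpolation space between them with parameter $1/2$. Summation by parts shows that each of the two norms is dual to the other under
\[
\langle f,g\rangle=\sum_kf_k(g_{k+1}-g_k).
\]
By the duality theorem for the complex method, this pairing identifies $Z_N^*$ isometrically with $Z_N$.

\begin{prp}\label{typeZ}
For all $N,n\geqslant2$ we have $T_n(Z_N)\lesssim\sqrt{\log n}$.
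\end{prp}

The idea is to extend vectors to functions on $\T=\R/\mathbb Z$, with a parametrization adapted to the given vectors, and to estimate half a derivative of these extensions.

Fix a smooth non-decreasing function $\chi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Let $J_1,\ldots,J_N$ be disjoint closed arcs of positive length, in cyclic order. For $f\in\C^N$, let $Rf$ be the smooth function that equals
\[
f_k+(f_{k+1}-f_k)\,\chi\big((x-y_k)/|J_k|\big)\quad\text{on }J_k=[y_k,y_k+|J_k|]
\]
and is constant on each gap between the arcs. Let $D^z$ be the Fourier multiplier with symbol $|2\pi\xi|^z$ for $\xi\neq0$ and $0$ for $\xi=0$. For an arc $I$, put
\begin{align*}
\osc_r(h;I)&=\Big(\frac1{|I|^2}\int_I\int_I|h(x)-h(x')|^r\,dx\,dx'\Big)^{1/r},\\
P_I\lambda&=\int_\T\frac{|I|\,\lambda(y)}{(|I|+\dist(y,I))^2}\,dy.
\end{align*}
Note that $P_I1\leqslant3$ and $P_\T\lambda=\int\lambda$. We write $2I$ for the concentric arc of twice the length, which is $\T$ if $|I|\geqslant1/2$.

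We need two standard consequences of Calder\'on--Zygmund theory \cite{S}. Let $U$ be $D^{it}$, or $D^{it}$ composed with the conjugate function operator, and let $B=(1+|t|)^3$. By the Mikhlin estimates, the kernel of $U$ has derivative $\lesssim B|x|^{-2}$ away from zero. Moreover, the weak $(1,1)$ norm and the $L_6$ norm of $U$ are $\lesssim B$. It follows that, for smooth $u$,
\begin{equation}\label{cz}
\osc_{6/7}(Uu;I)\lesssim B\,P_I|u|,\qquad\osc_6(Uu;I)\lesssim B\|u\|_\infty.
\end{equation}
Indeed, for $u1_{2I}$ use Kolmogorov's inequality and the $L_6$ bound, respectively. For the remainder $u_1$, the kernel estimate gives $|Uu_1(x)-Uu_1(x')|\lesssim BP_I|u|$ whenever $x,x'\in I$.

\begin{lem}\label{osc}
Let $\|f\|_{Z_N}<1$. There are $w_1,\ldots,w_N\geqslant0$ with $\sum w_k\leqslant1$ such that, for every choice of the arcs $J_k$ and every arc $I$,
\[
\osc_{3/2}(D^{1/2}Rf;I)\lesssim(P_I\lambda)^{1/2},\qquad\text{where }\lambda=\sum_k\frac{w_k}{|J_k|}1_{J_k}.
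\]
In particular, $\|D^{1/2}Rf\|_{3/2}\lesssim1$.
\end{lem}

\begin{proof}
Choose a bounded continuous function $F$ on the strip $0\leqslant\operatorname{Re}z\leqslant1$, analytic inside, with $F(1/2)=f$, $\|F(it)\|_{(0)}\leqslant1$ and $\|F(1+it)\|_{(1)}\leqslant1$. Let $\mu$ be the probability measure $dt/\cosh(\pi t)$. Define
\[
w_k=\frac1\kappa\int|F_{k+1}(it)-F_k(it)|\,(1+|t|)^3\,d\mu(t),\qquad\kappa=\int(1+|t|)^3\,d\mu(t).
\]
Then $\sum w_k\leqslant1$.

Put $G_z=D^{1-z}RF(z)$. For $x,x'\in I$, the function $\Psi(z)=G_z(x)-G_z(x')$ is bounded and continuous on the strip and analytic inside. The subharmonicity of $\log|\Psi|$ and Jensen's inequality give
\[
|\Psi(1/2)|\leqslant\Big(\int|\Psi(it)|^{6/7}d\mu\Big)^{7/12}\Big(\int|\Psi(1+it)|^6d\mu\Big)^{1/12}.
\]
Since $\frac7{12}+\frac1{12}=\frac23$, H\"older's inequality on $I\times I$ yields
\[
\osc_{3/2}(G_{1/2};I)\leqslant\Big(\int\osc_{6/7}(G_{it};I)^{6/7}d\mu\Big)^{7/12}\Big(\int\osc_6(G_{1+it};I)^6d\mu\Big)^{1/12}.
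\]

We have $G_{1+it}=D^{-it}(RF(1+it)-c)$ for any constant $c$. By \eqref{cz}, the second factor is therefore $\lesssim1$. Next, $G_{it}$ is the conjugate function of $D^{-it}u_t$, where $u_t=(RF(it))'$. By the choice of the $w_k$,
\[
\int(1+|t|)^3|u_t|\,d\mu(t)\lesssim\lambda\quad\text{pointwise on }\T.
\]
By \eqref{cz} and Jensen's inequality, the first factor is $\lesssim(P_I\lambda)^{1/2}$.

For the last assertion take $I=\T$, and recall that $D^{1/2}Rf$ has mean zero.
\end{proof}

\begin{lem}\label{reverse}
For every choice of the arcs and every $f$, we have $\|f\|_{Z_N}\lesssim\|D^{1/2}Rf\|_3$.
\end{lem}

\begin{proof}
Let $J_k'$ be the closure of the gap between $J_{k-1}$ and $J_k$, on which $Rf=f_k$. Let $R'$ be the extension operator associated with the arcs $J_k'$. Then
\[
\langle f,g\rangle=\int_\T Rf\,(R'g)'\,dx.
\]
Up to sign, differentiation is $D^{1/2}D^{1/2}$ composed with the conjugate function operator. By the M. Riesz theorem,
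\[
|\langle f,g\rangle|\lesssim\|D^{1/2}Rf\|_3\,\|D^{1/2}R'g\|_{3/2}.
\]
Apply Lemma \ref{osc} to $g$ and $R'$, and take the supremum over $\|g\|_{Z_N}<1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{typeZ}]
Let $f^1,\ldots,f^n\in Z_N$ satisfy $\|f^i\|<a_i$, where $\sum a_i^2=1$. Let $(w_{i,k})_k$ be given by Lemma \ref{osc} for $f^i/a_i$. Choose arcs with lengths
\[
|J_k|=\frac1{4N}+\frac12\sum_ia_i^2w_{i,k},
\]
which is possible because these lengths add up to at most $3/4$. Put $h_i=D^{1/2}Rf^i$ and $\nu_i=a_i^2\sum_kw_{i,k}|J_k|^{-1}1_{J_k}$. Then
\begin{equation}\label{nu}
\sum_i\nu_i\leqslant2,\qquad\osc_1(h_i;J)^2\lesssim P_J\nu_i\quad\text{for every arc }J.
\end{equation}

Let $I$ be a dyadic arc and let $M$ be the Hardy--Littlewood maximal operator. If $x\in J\subset I$, then splitting $\nu_i$ into its parts on and off $2I$ gives
\[
P_J\nu_i\lesssim M(\nu_i1_{2I})(x)+P_I\nu_i.
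\]
By \eqref{nu}, the right hand side bounds the square of the dyadic sharp function of $h_i$ relative to $I$. Write $(h_i)_I$ for the mean of $h_i$ over $I$. The dyadic Fefferman--Stein inequality on $I$ gives
\[
\int_I|h_i-(h_i)_I|^2\lesssim\int_IM(\nu_i1_{2I})+|I|\,P_I\nu_i.
\]
Since $M(\nu_i1_{2I})\leqslant2$, the weak $(1,1)$ inequality yields
\[
\int_IM(\nu_i1_{2I})\leqslant\frac{|I|}n+\int_{1/n}^2\big|\{M(\nu_i1_{2I})>s\}\big|\,ds\lesssim\frac{|I|}n+\log n\int_{2I}\nu_i.
\]
Summing over $i$ and using \eqref{nu}, we obtain
\[
\frac1{|I|}\int_I\sum_{i=1}^n|h_i-(h_i)_I|^2\lesssim\log n.
\]

Thus the $\ell_2^n$-valued function $(h_i)_i$, which has mean zero, has dyadic BMO norm $\lesssim\sqrt{\log n}$. By Lemma \ref{reverse} and the inequalities of Khintchine and John--Nirenberg,
\[
\E\Big\|\sum_i\e_if^i\Big\|_{Z_N}^2\lesssim\E\Big\|\sum_i\e_ih_i\Big\|_3^2\lesssim\Big\|\Big(\sum_i|h_i|^2\Big)^{1/2}\Big\|_3^2\lesssim\log n.\qedhere
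\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
By (b) and the self-duality of $Z_N$, we have $C_n(Z_N)\leqslant T_n(Z_N)\lesssim\sqrt{\log n}$. The same bounds hold for the $\ell_2$-sum $Y$ of the spaces $Z_N$.

For $1\leqslant j<N$, the vector $1_{\{1,\ldots,j\}}$ has norms $2$ and $1/2$ at the two endpoints, and hence norm at most one in $Z_N$. For $1\leqslant i<N$, the functional $f\mapsto f_i-f_N$ has norms at most $1/2$ and $2$ at the two endpoints, and hence norm at most one on $Z_N$. Its value at $1_{\{1,\ldots,j\}}$ is $1$ if $i\leqslant j$ and $0$ otherwise. By (d), $Y$ is not superreflexive. Any non-reflexive space $Z$ that is finitely representable in $Y$ has the required properties.
\end{proof}

By the Maurey--Pisier theorem \cite{MaP}, the space $Z$ has type $p$ and cotype $q$ for all $p<2<q$. Both parts of Theorem \ref{C} therefore apply to it, and neither holds with an exponent larger than $1/2$.

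\end{document}
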